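\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem*{mainthm}{Main theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\fp}{\operatorname{f.p.}}

\begin{document}

\title{Unobstructed deformations of $N=(2,2)$ superconformal field theories}
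\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the Bogomolov--Tian--Todorov theorem for two-dimensional conformal field theory. For a unitary $N=(2,2)$ theory, the first-order deformations given by the marginal chiral and twisted chiral fields and their conjugates integrate simultaneously to a formal family. At every order, the correlation functions are smooth and single-valued, the operator product expansion converges, the $N=(2,2)$ symmetry is preserved, and every chiral primary field stays chiral primary. The analytic hypotheses hold for unitary rational theories, and for these the family is nontrivial in every direction. This constructs, in genus zero and to all orders, the families predicted by Calabi--Yau sigma models around Gepner models. We also prove the conjecture of Linshaw and Qi on the rigidity of simple affine vertex algebras.
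\end{abstract}

\maketitle

\section{Introduction}

A deformation problem has two halves. One first lists the first-order deformations, and then decides which of them extend to all orders. The best-known complete answer to the second half is the Bogomolov--Tian--Todorov theorem: the deformations of a compact Calabi--Yau manifold are unobstructed.

For a vertex algebra $V$, Huang \cite{H1} identified the first-order deformations with a cohomology group $H^2_{1/2}(V,V)$. Kovalchuk and Qi \cite{KQ} showed how to compute this group when $V$ is freely generated, and left integrability for later work. The goal behind this theory is the moduli space of two-dimensional conformal field theories; see \cite{H2} and the introduction of \cite{LQ}. However, the rational vertex algebras examined in \cite{LQ,PR} are rigid. The families that physics predicts near a rational theory are of another kind. They deform the full theory, with its holomorphic and antiholomorphic halves together, and they do not preserve its chiral algebra. The central examples are the Calabi--Yau sigma models, which are expected to be deformations of Gepner's rational models \cite{Ge}.

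The physical recipe starts from a \emph{marginal} field $O$, that is, a primary field of weights $(1,1)$. It changes a correlation function $m(a_1,z_1;\dots;a_n,z_n)$ to first order by
\begin{equation}\label{intro}
(\delta_O m)(a_1,z_1;\dots;a_n,z_n)=\fp\frac1\pi\int_{\C}m(O,w;a_1,z_1;\dots;a_n,z_n)\,d^2w,
\end{equation}
where $\fp$ is the finite part of a divergent integral. Three difficulties arise at higher orders. The iterated integrals have overlapping divergences. The operator product expansion must remain convergent and associative. Finally, $O$ usually ceases to be marginal, and then the deformation is obstructed. Dixon \cite{D} argued that the last difficulty disappears for the marginal fields built from chiral primaries of an $N=(2,2)$ theory. We prove this prediction and resolve the other two difficulties.

\begin{mainthm}[Theorems \ref{main} and \ref{effective}]
Let $(F,m_0)$ be a unitary $N=(2,2)$ theory in the sense of Section \ref{prelim}. Let $\cM\subset F$ be the span of the states of weights $(\frac12,\frac12)$ and charges $(\pm1,\pm1)$, and let $t_1,\dots,t_d$ be linear coordinates on $\cM$. Then there is a canonical $N=(2,2)$ theory over $\C[[t_1,\dots,t_d]]$ which reduces to $m_0$ at $t=0$, and whose derivative in the direction $\phi\in\cM$ is \eqref{intro} for the marginal field attached to $\phi$. All chiral primaries remain chiral primary. If $(F,m_0)$ is rational, the family is nontrivial in every direction.
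\end{mainthm}

Our theories are the full field algebras of Huang and Kong \cite{HK}, with a boundedness condition modeled on Segal's axioms \cite{S}. We verify this condition for unitary rational theories. The Gepner model of the quintic threefold then lies in a family with $204=2(101+1)$ parameters, and that of the quartic K3 surface in one with $80$.

The proof uses no multiple integrals. We show that \eqref{intro} gives a first-order deformation of any theory defined over an Artin ring, with the same bounds. A Ward identity shows that this deformation preserves the chiral primaries, so the marginal fields survive. We then integrate along the Euler vector field, one order at a time. This last step follows the $T^1$-lifting proof of the Bogomolov--Tian--Todorov theorem by Ran and Kawamata \cite{Ra,Ka}.

Several ingredients come from physics. The first-order formula and its effect on the Virasoro modes appear in \cite{CNW,RSZ}, and Segal \cite{S} discusses deformations by $(1,1)$ fields. Holland and Hollands \cite{HH} used a recursion in the coupling constant to prove associativity of the operator product expansion in perturbative $\varphi^4$ theory. Hollands \cite{Ho} formulated the corresponding flow for conformal theories. Physical arguments for exact marginality are given in \cite{D,GK}. On the mathematical side, Moriwaki \cite{M} constructed the current-current deformations, where $O$ is a product of two free currents. Kriz \cite{Kr} studied Gepner models with a different definition of perturbative deformation, and reported obstructions for the quintic. In the present framework, logarithms are allowed and the perturbing field is corrected at every order. We know of no earlier proof of unobstructedness.

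The result is formal in $t$ and concerns Neveu--Schwarz fields in genus zero. We do not prove convergence in $t$, universality of the family, or an identification with a geometric sigma model.

Section \ref{prelim} contains the definitions. Section \ref{first} constructs the first-order deformation over an Artin ring. Section \ref{chiral} treats chiral primaries, and Section \ref{integ} carries out the induction. Section \ref{examples} gives examples, and ends with a short, independent proof of the rigidity conjecture of \cite{LQ} for simple affine vertex algebras.

\section{Preliminaries}\label{prelim}

\subsection{State spaces}
Let $F=\bigoplus_{h,\bar h\ge0}F_{h,\bar h}$ be a complex superspace with a vector $\one\in F_{0,0}$. We assume that $2(h-\bar h)$ is an integer whenever $F_{h,\bar h}\ne0$, and that it gives the parity. We also assume that each $F_\Delta=\bigoplus_{h+\bar h=\Delta}F_{h,\bar h}$ is a finite-dimensional normed space. The symbols $\Delta,\Delta'$ range over the values with $F_\Delta\neq0$.

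A family of numbers or operators indexed by $(\Delta',\Delta)$ is \emph{tame} if its norm is $O(e^{\eta(\Delta+\Delta')})$ for every $\eta>0$. Throughout, we assume that
\begin{equation}\label{gap}
\text{the family }(\Delta'-\Delta)^{-1},\ \Delta'\ne\Delta,\text{ is tame.}
\end{equation}
This holds if the $\Delta$ lie in finitely many cosets of $\Z$. It implies that $\sum_\Delta x^\Delta<\infty$ for $0<x<1$.

The letter $R$ denotes a finite-dimensional commutative local $\C$-algebra, with maximal ideal $\n$. Put $F_R=F\otimes R$ and $\overline F_R=\prod_\Delta F_\Delta\otimes R$, with projections $P_\Delta$. A basis of $R$ gives norms on all the $F_\Delta\otimes R$. Limits, derivatives and integrals in $\overline F_R$ are taken componentwise.

\subsection{Field algebras}
Let $z_1,\dots,z_n\in\C$ be distinct. Positive radii $(r_1,\dots,r_n;\rho)$ are \emph{admissible} if the closed discs $|w-z_i|\le r_i$ are disjoint and lie in the open disc $|w|<\rho$.

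\begin{nota}
We write $\ba=(a_1,z_1;\dots;a_n,z_n)$ for a list of vectors at distinct points. The list $\ba+z$ has every point translated by $z$. The list $B^{[i]}\ba$ has the operator $B$ applied to $a_i$, with the Koszul sign. Brackets are supercommutators.
\end{nota}

\begin{defn}
A \emph{field algebra over $R$} assigns a vector $m(\ba)\in\overline F_R$ to each nonempty list $\ba$. It is even and $R$-multilinear in the $a_i\in F_R$, and smooth in the $z_i$. We require the following.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item \emph{Symmetry and vacuum.} The map $m$ is supersymmetric in the pairs $(a_i,z_i)$. We have $m(a,0)=a$ and $m(\one,z)=\one$, and $m(\one,z;\ba)=m(\ba)$.
\item \emph{Boundedness.} If $(r_1,\dots,r_n;\rho)$ is admissible on a compact set of configurations, there is a constant $C$ such that, on this set,
\[
\|P_\Delta m(\ba)\|\le C\rho^\Delta\prod_i r_i^{-\Delta_i}\|a_i\|
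\qquad\text{for all }\Delta,\Delta_i\text{ and all }a_i\in F_{\Delta_i}\otimes R.
\]
\item \emph{Operator product expansion.} Let $\ba$ have points $x_i$, and let $\bb$ be a possibly empty list with points $y_j$. If $\max|x_i|<\min|y_j-z|$, then
\[
m(\ba+z;\bb)=m(m(\ba),z;\bb):=\sum_\Delta m(P_\Delta m(\ba),z;\bb).
\]
\end{enumerate}
The vertex operator is $Y(a,z)b=m(a,z;b,0)$.
\end{defn}

\begin{rema}\label{conv}
Admissibility is an open condition, so (F2) also holds with the $r_i$ slightly larger and $\rho$ slightly smaller. Hence, when the maps $m$ are composed along nested admissible discs, each intermediate $\Delta$ carries a factor $x^\Delta$ with $x<1$. The resulting multiple series converge absolutely and locally uniformly. This remains true if we insert, on any of the circles, an operator whose blocks are $r^{\Delta'-\Delta}$ times a tame family, where $r$ is the radius of that circle. These estimates justify the exchanges of sums and integrals below.

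Taking radii close to $1$ in (F2) also shows that, for fixed $a$, the family $P_{\Delta'}Y(a,w)P_\Delta$ is tame, uniformly on $|w|=1$.
\end{rema}

\subsection{Currents and Ward identities}
A \emph{left current} is a vector $X\in F_{h,0}$ such that
\[
Y(X,z)=\sum_{n\in\Z}X_{(n)}z^{-n-1},\qquad X_{(n)}:F_{k,\bar k}\otimes R\to F_{k+h-n-1,\bar k}\otimes R.
\]
Right currents are defined in the same way, with $\bar z$ and the second weight. The modes of a current are tame by Remark \ref{conv}. Every statement about left currents has a counterpart for right currents, with the same proof.

\begin{lemma}
For a left current $X$,
\begin{align}
m(X,z;\ba)&=\sum_{n<0}z^{-n-1}X_{(n)}m(\ba)+\sum_i\sum_{n\ge0}(z-z_i)^{-n-1}m(X_{(n)}^{[i]}\ba),\label{ward}\\
[X_{(n)},Y(a,w)]&=\sum_{k\ge0}\binom nk w^{n-k}Y(X_{(k)}a,w),\label{comm}\\
X_{(0)}m(\ba)&=\sum_i m(X_{(0)}^{[i]}\ba).\label{der}
\end{align}
\end{lemma}

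\begin{proof}
Since $Y(X,x)\one=m(X,x)$ is smooth, $X_{(n)}\one=0$ for $n\ge0$. Applying (F3) to $X$ alone shows that $m(X,z;\ba)$ is holomorphic in $z$. Applying it to the pair $X,a_i$ gives the Laurent expansion at $z_i$. Applying it to $\ba$ gives the expansion $\sum_n z^{-n-1}X_{(n)}m(\ba)$ at infinity. The weights are nonnegative, so every component has poles of finite order and is rational in $z$. Formula \eqref{ward} is its partial fraction decomposition. The other two formulas follow from the residue theorem.
\end{proof}

\subsection{Conformal theories}
\begin{defn}
A \emph{conformal theory over $R$} is a field algebra with a left current $\omega\in F_{2,0}$ and a right current $\bar\omega\in F_{0,2}$. Their modes $L_n=\omega_{(n+1)}$ and $\bar L_n=\bar\omega_{(n+1)}$ must satisfy:
\begin{enumerate}[label=(F\arabic*),leftmargin=*,start=4]
\item $\partial_{z_i}m(\ba)=m(L_{-1}^{[i]}\ba)$ and $\partial_{\bar z_i}m(\ba)=m(\bar L_{-1}^{[i]}\ba)$.
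\item On $F_{h,\bar h}\otimes R$ we have $L_0=h+N$ and $\bar L_0=\bar h+N$, with the same operator $N\equiv0\pmod\n$.
\item The $L_n$, and also the $\bar L_n$, satisfy the Virasoro relations with a central charge in $\C$.
\end{enumerate}
\end{defn}

By (F4), $L_{-1}$ and $\bar L_{-1}$ commute. With \eqref{der} this gives $m(a,w)=e^{wL_{-1}+\bar w\bar L_{-1}}a$. For a left current $Z$, formula \eqref{ward} at $z=0$ now reads
\begin{equation}\label{skew}
Y(a,w)Z=\pm\Big(Z_{(-1)}m(a,w)+\sum_{n\ge0}(-w)^{-n-1}e^{wL_{-1}+\bar w\bar L_{-1}}Z_{(n)}a\Big).
\end{equation}
This has no negative powers of $\bar w$. Taking $a$ to be a right current and using \eqref{comm}, we see that left and right modes supercommute. So far only (F1)--(F4) were used.

Formula \eqref{comm} for $L_0$ and $\bar L_0$, together with (F4) and (F5), determines the dependence of $Y(a,w)b$ on $w$. If $a,b$ have weights $(h,\bar h),(k,\bar k)$, then the component of weights $(l,\bar l)$ has the form
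\begin{equation}\label{mono}
w^{l-h-k}\,\bar w^{\bar l-\bar h-\bar k}\times(\text{a polynomial in }\log|w|).
\end{equation}
We write $[w^\alpha\bar w^\beta]$ for the coefficient of $w^\alpha\bar w^\beta(\log|w|)^0$. The logarithms record the variation $N$ of the conformal weights.

\subsection{$N=(2,2)$ theories}
An \emph{$N=(2,2)$ theory} is a conformal theory with further left currents $J,G^\pm$ and right currents $\bar J,\bar G^\pm$, of weights $1$ and $\frac32$. The modes $J_n=J_{(n)}$ and $G^\pm_r=G^\pm_{(r+1/2)}$ satisfy
\begin{gather*}
[L_n,J_k]=-kJ_{n+k},\qquad [L_n,G^\pm_r]=(\tfrac n2-r)G^\pm_{n+r},\qquad [J_n,J_k]=\tfrac c3\,n\,\delta_{n+k,0},\\
[J_n,G^\pm_r]=\pm G^\pm_{n+r},\qquad [G^\pm_r,G^\pm_s]=0,\\
[G^+_r,G^-_s]=2L_{r+s}+(r-s)J_{r+s}+\tfrac c3(r^2-\tfrac14)\delta_{r+s,0},
\end{gather*}
and likewise with bars. A theory over $\C$ is \emph{unitary} if $F$ has an inner product for which $L_n^*=L_{-n}$, $J_n^*=J_{-n}$, $(G^+_r)^*=G^-_{-r}$, and likewise with bars. The eigenvalues $q,\bar q$ of $J_0,\bar J_0$ are the \emph{charges}.

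A theory over $\C[[t_1,\dots,t_d]]$ means a compatible system of theories over the quotients by powers of the maximal ideal. Thus each coefficient in $t$ of the series in (F3) converges, in the same domain as at $t=0$.

\section{The first-order deformation attached to a marginal field}\label{first}

In this section $m$ is any conformal theory over $R$. We fix a \emph{marginal field}: a vector $O\in F_{1,1}\otimes R$ with $L_0O=\bar L_0O=O$ and $L_nO=\bar L_nO=0$ for $n>0$. The measure $d^2w$ is Lebesgue measure.

\subsection{The regularized integral}
\begin{lemma}\label{K}
There are maps $K(r):F_R\to\overline F_R$, for $r>0$, such that
\begin{equation}\label{annulus}
K(r')-K(r)=\frac1\pi\int_{r<|w|<r'}Y(O,w)\,d^2w .
\end{equation}
Moreover, $P_{\Delta'}K(r)P_\Delta=r^{\Delta'-\Delta}\,p_{\Delta',\Delta}(\log r)$, where the polynomials $p_{\Delta',\Delta}$ have bounded degree and tame coefficients, and $p_{\Delta,\Delta}(0)=0$.
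\end{lemma}

\begin{proof}
Put $D=L_0+\bar L_0$ and $A=\frac1\pi\int_0^{2\pi}Y(O,e^{i\vartheta})\,d\vartheta$. Since $DO=2O$, formula \eqref{comm} gives $Y(O,sw)=s^{-2}s^{\ad D}Y(O,w)$ for $s>0$. So the right side of \eqref{annulus} is $\int_r^{r'}s^{\ad D}A\,ds/s$. On the block $(\Delta',\Delta)$ define
\[
K(r)=(\ad D)^{-1}r^{\ad D}A\quad\text{if }\Delta'\ne\Delta,\qquad
K(r)=\int_1^r s^{\ad D}A\,\frac{ds}s\quad\text{if }\Delta'=\Delta .
\]
On this block $\ad D=\Delta'-\Delta+2\ad N$, and $(\ad N)^\ell=0$ as soon as $\n^\ell=0$. The coefficients are therefore polynomials of bounded degree in $A$, $N$ and $(\Delta'-\Delta)^{-1}$. These are tame by Remark \ref{conv} and \eqref{gap}.
\end{proof}

Given $\ba$, choose admissible radii. Let $U$ be the compact region $|w|\le\rho$, $|w-z_i|\ge r_i$. Define $m'=\delta_Om$ by
\begin{equation}\label{def}
m'(\ba)=\frac1\pi\int_U m(O,w;\ba)\,d^2w+\sum_i m\big(K(r_i)^{[i]}\ba\big)-K(\rho)\,m(\ba).
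\end{equation}
The series converge by Remark \ref{conv}.

\begin{lemma}\label{finitepart}
The vector $m'(\ba)$ does not depend on the radii. It is the finite part of the integral over $U$. That is, as $r_i\to0$ and $\rho\to\infty$, each component of the first term in \eqref{def} equals that of $m'(\ba)$, plus a finite combination of the functions $r_i^\alpha\log^kr_i$ and $\rho^\alpha\log^k\rho$ with $(\alpha,k)\ne(0,0)$, plus $o(1)$.
\end{lemma}

\begin{proof}
By (F3), the integrand is $m(Y(O,w-z_i)^{[i]}\ba)$ for $0<|w-z_i|\le r_i$. It is $Y(O,w)m(\ba)$ for $|w|\ge\rho$. So \eqref{annulus} shows that shrinking $r_i$ or enlarging $\rho$ leaves \eqref{def} unchanged. By Lemma \ref{K}, the terms containing $K$ are convergent series in the stated functions, with no constant term. Only finitely many exponents of $r_i$ are $\le0$, and only finitely many exponents of $\rho$ are $\ge0$. The remaining tails tend to zero by the same lemma.
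\end{proof}

In particular, $\delta_Om$ does not depend on the norms. It is linear in $O$ and commutes with change of the base ring.

\subsection{The cocycle equation}
Write $R[\epsilon]$ for $R[\epsilon]/(\epsilon^2)$.

\begin{prop}\label{cocycle}
The map $m+\epsilon m'$ is a field algebra over $R[\epsilon]$.
\end{prop}

\begin{proof}
The integral in \eqref{def} is smooth in the $z_i$. The two series are smooth as well, because derivatives insert the tame operators $L_{-1}$ and $\bar L_{-1}$.

(F1). Supersymmetry is clear, and $m'(a,0)=0$ by \eqref{annulus}. At a point carrying $\one$ the integrand is smooth, so deleting this point does not change the finite part. Finally $m'(\one,z)=0$, since each component of $m(O,w)$ is a polynomial.

(F2). Given admissible $(r_i;\rho)$, evaluate \eqref{def} with admissible $(r_i';\rho')$ such that $r_i'>r_i$ and $\rho'<\rho$. Every $w\in U$ is then at a uniformly positive distance from the original circles. So (F2) for $m$, with a small extra disc around $w$, bounds the integral as required.

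For the term containing $K(r_i')$, there is $x<1$ such that, for every $\eta>0$, its $\Delta$-component is bounded by a constant times
\[
\rho^\Delta\prod_{j\ne i}r_j^{-\Delta_j}\prod_j\|a_j\|\;\sum_{\Delta'}(x/r_i')^{\Delta'}\,(r_i')^{\Delta'-\Delta_i}e^{\eta(\Delta'+\Delta_i)}.
\]
For small $\eta$ the last sum is $O(r_i^{-\Delta_i})$. Similarly, the term containing $K(\rho')$ produces the sum $\sum_{\Delta'}(\rho')^{\Delta-\Delta'}e^{\eta(\Delta+\Delta')}(x\rho')^{\Delta'}$, which is $O(\rho^\Delta)$.

(F3). We must prove the cocycle equation
\begin{equation}\label{cocycle-eq}
m'(\ba+z;\bb)=m'(m(\ba),z;\bb)+m(m'(\ba),z;\bb).
\end{equation}
Choose $s$ with $\max|x_i|<s<\min|y_j-z|$. Use a small radius $r$ at each point and a large radius $\rho$. The circle $|w-z|=s$ divides the region $U$ for the left side into an inner part $U_{\rm in}$ and an outer part $U_{\rm out}$.

On the right side, take $s$ as the radius at $z$ in the first term, and as the outer radius in the second. By (F3) for $m$ and Remark \ref{conv},
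\begin{align*}
m'(m(\ba),z;\bb)={}&\frac1\pi\int_{U_{\rm out}}m(O,w;\ba+z;\bb)\,d^2w+\sum_j m\big(\ba+z;K(r)^{[j]}\bb\big)\\
&-K(\rho)\,m(\ba+z;\bb)+m\big(K(s)m(\ba),z;\bb\big),\\
m(m'(\ba),z;\bb)={}&\frac1\pi\int_{U_{\rm in}}m(O,w;\ba+z;\bb)\,d^2w+\sum_i m\big(K(r)^{[i]}\ba+z;\bb\big)\\
&-m\big(K(s)m(\ba),z;\bb\big).
\end{align*}
The two terms containing $K(s)$ are the same absolutely convergent double series. They cancel, and the remaining terms add up to the left side of \eqref{cocycle-eq}.
\end{proof}

\subsection{Currents that survive}
A left current $X$ is \emph{compatible with $O$} if
\begin{equation}\label{compat}
X_{(0)}O=L_{-1}X_{(1)}O,\qquad X_{(n)}O=0\quad(n\ge2).
\end{equation}
For right currents, replace $L_{-1}$ by $\bar L_{-1}$. Both $\omega$ and $\bar\omega$ are compatible with $O$.

\begin{prop}\label{currents}
A compatible left current $X$ is a left current of $m+\epsilon m'$. Its modes are $X_{(n)}+\epsilon X'_{(n)}$, where
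\begin{equation}\label{modes}
X'_{(n)}=-[w^{-n}\bar w^{-1}]\,Y(X_{(1)}O,w).
\end{equation}
Moreover, $X'_{(n)}Z=0$ for every left current $Z$ of $m$.
\end{prop}

\begin{proof}
Put $\Lambda=X_{(1)}O$. By \eqref{ward} and \eqref{compat},
\begin{align*}
m(X,z;O,w;a,0)={}&\sum_{n<0}z^{-n-1}X_{(n)}Y(O,w)a+\sum_{n\ge0}z^{-n-1}Y(O,w)X_{(n)}a\\
&+\partial_w\,\frac{Y(\Lambda,w)a}{z-w}.
\end{align*}
We take the finite part of the integral in $w$. Each component of the first two sums is a finite sum of functions \eqref{mono}. These are smooth at $w=z$, and their integrals over $r<|w|<\rho$ have no constant term. So they contribute nothing.

For the last term use Stokes' formula
\[
\frac1\pi\int_U\partial_wg\,d^2w=\frac i{2\pi}\oint_{\partial U}g\,d\bar w .
\]
The circle around $z$ contributes $o(1)$, because $\oint d\bar w/(w-z)=0$ on it. On a counterclockwise circle centered at $0$, the constant term of $\frac i{2\pi}\oint g\,d\bar w$ is $[w^0\bar w^{-1}]g$. Now $(z-w)^{-1}$ equals $-\sum_{n<0}w^nz^{-n-1}$ on the outer circle. It equals $\sum_{n\ge0}w^nz^{-n-1}$ on the inner circle, which is oriented clockwise. Hence
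\[
m'(X,z;a,0)=\sum_{n\in\Z}z^{-n-1}X'_{(n)}a
\]
with $X'_{(n)}$ as in \eqref{modes}. If $X$ has weight $h$, then $\Lambda$ has weights $(h-1,1)$, so $X'_{(n)}$ has the required degree by \eqref{mono}. The last assertion follows from \eqref{skew}.
\end{proof}

\begin{thm}\label{firstorder}
The map $m+\epsilon\,\delta_Om$ is a conformal theory over $R[\epsilon]$, with the same central charges. If $m$ is an $N=(2,2)$ theory and its eight currents are compatible with $O$, then $m+\epsilon\,\delta_Om$ is an $N=(2,2)$ theory.
\end{thm}

\begin{proof}
We check (F4) by differentiating \eqref{def}. The motion of the $i$-th disc contributes a boundary integral, and we get
\[
\partial_{z_i}m'(\ba)=m'(L_{-1}^{[i]}\ba)+m\big(B(r_i)^{[i]}\ba\big),\qquad
B(r)=[L_{-1},K(r)]-\frac i{2\pi}\oint_{|w|=r}Y(O,w)\,d\bar w .
\]
We have $[L_{-1},Y(O,w)]=\partial_wY(O,w)$. So $B(r)$ is independent of $r$, by \eqref{annulus} and Stokes' formula. It therefore equals its constant term, which is $-[w^0\bar w^{-1}]Y(O,w)$. By \eqref{modes} this is $L'_{-1}$, as required. The derivative in $\bar z_i$ is treated in the same way.

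Formula \eqref{modes} and its counterpart for right currents give
\begin{equation}\label{anom}
L_0'=\bar L_0'=-[w^{-1}\bar w^{-1}]\,Y(O,w).
\end{equation}
This proves (F5).

It remains to check the Virasoro and $N=2$ relations. By \eqref{comm} and (F4), they are equivalent to the usual formulas for the products $X_{(n)}Z$, $n\ge0$, of the generating currents of one chirality. These formulas express the products through $\one$, the currents, and their images under $L_{-1}$ or $\bar L_{-1}$. By the last assertion of Proposition \ref{currents}, neither side is deformed.
\end{proof}

\begin{rema}
By \eqref{anom}, the weight of $O$ changes by the coefficient of $|w|^{-2}$ in $-Y(O,w)O$. This is the familiar leading term of the beta function. It is the reason why Theorem \ref{firstorder} cannot be iterated in general.
\end{rema}

\section{Chiral primaries under deformation}\label{chiral}

From now on $(F,m_0)$ is a unitary $N=(2,2)$ theory over $\C$.

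\subsection{Protected deformations}
We recall the standard consequences of unitarity \cite{LVW}. For a sign $\sigma$,
\begin{equation}\label{bps}
[G^\sigma_{-1/2},G^{-\sigma}_{1/2}]=2L_0-\sigma J_0 ,
\end{equation}
and the two operators on the left are adjoint. Hence $2h\ge|q|$ and $2\bar h\ge|\bar q|$ on $F$.

For signs $\sigma,\bar\sigma$, let $\cC^{\sigma\bar\sigma}$ be the span of the vectors with $2h=\sigma q$ and $2\bar h=\bar\sigma\bar q$. These are the four spaces of \emph{chiral primaries}. By positivity, $\cC^{\sigma\bar\sigma}$ is killed by
\begin{equation}\label{four}
G^\sigma_{-1/2},\qquad G^{-\sigma}_{1/2},\qquad \bar G^{\bar\sigma}_{-1/2},\qquad \bar G^{-\bar\sigma}_{1/2}.
\end{equation}
Put $\cM^{\sigma\bar\sigma}=\cC^{\sigma\bar\sigma}\cap F_{1/2,1/2}$ and $\cM=\bigoplus_{\sigma,\bar\sigma}\cM^{\sigma\bar\sigma}$.

Over an Artin ring there is no positivity. We keep instead its two consequences.

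\begin{defn}
A \emph{protected deformation} over $R$ is an $N=(2,2)$ theory on $F_R$ which reduces to $m_0$ modulo $\n$, has the same eight currents and central charges, and satisfies:
\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item $J_0$ and $\bar J_0$ are the $R$-linear extensions of the undeformed operators.
\item For all $\sigma,\bar\sigma$, the deformed operators \eqref{four} vanish on $\cC^{\sigma\bar\sigma}\otimes R$.
\end{enumerate}
\end{defn}

By (P1) and the $N=2$ relations, each deformed mode shifts $(h,\bar h,q,\bar q)$ in the same way as the undeformed mode. Let $\Pi^{\sigma\bar\sigma}$ be the projection onto $\cC^{\sigma\bar\sigma}\otimes R$ defined by this grading. It commutes with the operators \eqref{four}, because they preserve $2h-\sigma q$ and $2\bar h-\bar\sigma\bar q$. This does not use (P2).

\subsection{The marginal fields}
Let $m$ be a protected deformation. For $\phi\in\cM^{\tau\bar\tau}$ define
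\begin{equation}\label{Ophi}
O_\phi(m)=G^{-\tau}_{-1/2}\,\bar G^{-\bar\tau}_{-1/2}\,\phi ,
\end{equation}
using the modes of $m$. Extend this linearly to $\cM$.

\begin{lemma}\label{marginal}
The field $O=O_\phi(m)$ is marginal and is compatible with all eight currents. Moreover, $J_{(1)}O=\bar J_{(1)}O=0$, and $O\neq0$ if $\phi\ne0$.
\end{lemma}

\begin{proof}
Take $\phi\in\cM^{\tau\bar\tau}$. By symmetry it suffices to treat the left currents and $\tau=+$. Every positive left mode other than $G^-_{1/2}$ lowers $2h-q$, and therefore kills $\phi$. By (P2), so do $G^-_{1/2}$ and $G^+_{-1/2}$. Then \eqref{bps} gives $2L_0\phi=J_0\phi=\phi$.

The vector $\psi=\bar G^{-\bar\tau}_{-1/2}\phi$ has the same properties, since left and right modes supercommute. For $O=G^-_{-1/2}\psi$, the $N=2$ relations now give
\begin{gather*}
L_nO=\delta_{n,0}O,\qquad J_nO=0\quad(n\ge0),\qquad G^-_rO=0\quad(r\ge-\tfrac12),\\
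G^+_{-1/2}O=2L_{-1}\psi,\qquad G^+_{1/2}O=2\psi,\qquad G^+_rO=0\quad(r\ge\tfrac32).
\end{gather*}
These are the required identities. They also show that, for any $\phi\in\cM$, the vector $\bar G^{\bar\tau}_{1/2}G^\tau_{1/2}O_\phi$ is four times the component of $\phi$ in $\cM^{\tau\bar\tau}$.
\end{proof}

\subsection{Protection persists}
The next statement plays the role of the Tian--Todorov lemma. It is not a consequence of the grading, which would allow $G^+_{-1/2}$ to map a chiral primary of charges $(1,1)$ to one of charges $(2,1)$.

\begin{prop}\label{protect}
Let $m$ be a protected deformation over $R$, and let $O=O_\phi(m)$ with $\phi\in\cM$. Then $m+\epsilon\,\delta_Om$ is a protected deformation over $R[\epsilon]$.
\end{prop}

\begin{proof}
It is an $N=(2,2)$ theory by Theorem \ref{firstorder} and Lemma \ref{marginal}. Since $J_{(1)}O=\bar J_{(1)}O=0$, formula \eqref{modes} gives (P1).

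For (P2), we may assume by linearity that $\phi\in\cM^{\tau\bar\tau}$. Fix $\sigma,\bar\sigma$ and put $\Pi=\Pi^{\sigma\bar\sigma}$. Let $Q$ be one of the two left operators in \eqref{four}. It is a mode of a current $X\in\{G^+,G^-\}$. Its variation $Q'$ commutes with $\Pi$, by (P1) for the deformed theory. By \eqref{modes}, it therefore suffices to prove
\begin{equation}\label{vanish}
\Pi\,Y(X_{(1)}O,w)\,\Pi=0 .
\end{equation}

We have $X_{(1)}O=\bar G^{-\bar\tau}_{-1/2}\chi$, where $\chi=X_{(1)}G^{-\tau}_{-1/2}\phi$ is killed by all positive right modes. So \eqref{comm} gives, for every $r$,
\[
\bar w^{\,r+1/2}\,Y(X_{(1)}O,w)=\big[\bar G^{-\bar\tau}_r,\,Y(\chi,w)\big].
\]
Choose $r=-\frac12$ if $\bar\tau=-\bar\sigma$, and $r=\frac12$ if $\bar\tau=\bar\sigma$. In both cases $\bar Q=\bar G^{-\bar\tau}_r$ is one of the operators \eqref{four}. Then $\Pi\bar Q=\bar Q\Pi=0$ by (P2) for $m$, and \eqref{vanish} follows. Exchanging left and right treats the other two operators.
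\end{proof}

\section{Integration to all orders}\label{integ}

\subsection{Main theorem and its proof}
Choose a basis $\phi_1,\dots,\phi_d$ of $\cM$, with dual coordinates $t_1,\dots,t_d$. Let $\theta=\sum_i t_i\,\partial/\partial t_i$. For a protected deformation $m$, write $\delta_im$ for $\delta_Om$ with $O=O_{\phi_i}(m)$.

\begin{thm}\label{main}
There is a unique protected deformation $m$ of $m_0$ over $\C[[t_1,\dots,t_d]]$ such that
\begin{equation}\label{flow}
\theta\,m(\ba)=\sum_{i=1}^d t_i\,(\delta_im)(\ba)
\end{equation}
for every list $\ba$ of vectors in $F$. In particular, $m=m_0+\sum_it_i\,\delta_im_0+O(t^2)$.
\end{thm}

\begin{proof}
Let $\mathfrak t=(t_1,\dots,t_d)$ and $R_n=\C[[t]]/\mathfrak t^{n+1}$. Equation \eqref{flow} determines the part of $m$ of degree $n+1$ from the parts of lower degree. This proves uniqueness.

For existence, suppose that $m_n$ is a protected deformation over $R_n$ satisfying \eqref{flow} modulo $\mathfrak t^{n+1}$. The theory $m_0$ starts the induction. By Proposition \ref{protect},
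\[
m_n+\sum_i\epsilon_i\,\delta_im_n
\]
is a protected deformation over $R_n[\epsilon_1,\dots,\epsilon_d]/(\epsilon_1,\dots,\epsilon_d)^2$. Indeed, each axiom can be checked on the coefficient of one $\epsilon_i$ at a time.

The space $I=\mathfrak t/\mathfrak t^{n+2}$ is an $R_n$-module. Give $R_n\oplus I$ the ring structure in which $I$ has square zero. Base change along $\epsilon_i\mapsto(0,t_i)$ gives a protected deformation
\[
\widetilde m=\Big(m_n,\ \sum_it_i\,\delta_im_n\Big)\quad\text{over }R_n\oplus I .
\]

Since $\theta$ is a derivation, the map
\[
\iota:R_{n+1}\to R_n\oplus I,\qquad f\mapsto(f\bmod\mathfrak t^{n+1},\ \theta f)
\]
is a ring homomorphism. On polynomials of degree $n+1$, the operator $\theta$ is multiplication by $n+1\ne0$. So $\iota$ is injective, and its image consists of the pairs $(g,u)$ with $u\equiv\theta g\pmod{\mathfrak t^{n+1}}$.

By the induction hypothesis, all coefficients of $\widetilde m$ on vectors from $F$ lie in this image. Thus $\widetilde m$ is the base change along $\iota$ of a unique family of multilinear maps $m_{n+1}$ over $R_{n+1}$. Smoothness and (F2) pass to $m_{n+1}$ by applying a $\C$-linear left inverse of $\iota$. All other axioms are identities or conditions on degrees, so they hold because $\iota$ is injective.

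Hence $m_{n+1}$ is a protected deformation extending $m_n$. By construction, $\theta m_{n+1}=\sum_it_i\,\delta_im_n$. Since $\delta_i$ commutes with base change, this equals $\sum_it_i\,\delta_im_{n+1}$ modulo $\mathfrak t^{n+2}$. The induction is complete.
\end{proof}

\subsection{Consequences}
Equation \eqref{flow} does not depend on the basis of $\cM$, so the family is canonical. We record two consequences. The first extends mirror isomorphisms, such as those found by Greene and Plesser \cite{GP} for Gepner models, away from the initial point. The second is a form of the nonrenormalization statement of \cite{DG}.

\begin{cor}
Let $f$ be a mirror isomorphism between two unitary $N=(2,2)$ theories. That is, $f$ is an isomorphism of conformal theories which preserves $J,G^\pm$ and sends $\bar J\mapsto-\bar J$, $\bar G^\pm\mapsto\bar G^\mp$. Then $f$ is a mirror isomorphism between their formal families, under the identification of parameters $\cM^{\sigma,\bar\sigma}\to\cM^{\sigma,-\bar\sigma}$ that it induces.
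\end{cor}

\begin{proof}
The definition of a protected deformation and the formulas \eqref{Ophi} and \eqref{flow} are invariant under this relabeling. Apply uniqueness.
\end{proof}

\begin{cor}
For $a,b\in\cC^{\sigma\bar\sigma}$, the chiral ring product $\Pi^{\sigma\bar\sigma}Y(a,z)b$ is undeformed on the subfamily where the coordinates on $\cM^{\sigma\bar\sigma}$ vanish.
\end{cor}

\begin{proof}
Let $\phi\in\cM^{\tau\bar\tau}$ with $(\tau,\bar\tau)\ne(\sigma,\bar\sigma)$. Then $O_\phi=Q\chi$ for some $\chi$, where $Q$ is $G^\sigma_{-1/2}$ or $\bar G^{\bar\sigma}_{-1/2}$. By \eqref{der} and (P2),
\[
\Pi^{\sigma\bar\sigma}m(O_\phi,w;a,z;b,0)=\Pi^{\sigma\bar\sigma}Q\,m(\chi,w;a,z;b,0)=0 .
\]
By Lemma \ref{finitepart} and \eqref{flow}, $\theta$ kills the product on this subfamily.
\end{proof}

\section{Examples}\label{examples}

\subsection{Rational theories}
Let $V^L,V^R$ be unitary strongly rational vertex operator algebras. Let $F$ be a supercommutative algebra in $\Rep(V^L)\boxtimes\Rep(V^R)^{\rm rev}$ whose twist is its parity. Assume that $F$ is a sum of tensor products of unitary modules, and give it the corresponding Hilbert norm.

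Huang and Kong \cite{HK,Ko} construct correlation functions from such an algebra, by analytic continuation of products of intertwining operators. They treat even algebras; for a superalgebra the only change is the Koszul sign in commutativity. These functions satisfy (F1) and (F3)--(F6). Locally on configuration space they are finite sums
\begin{equation}\label{blocks}
\sum_\alpha\Phi_\alpha(z_1,\dots,z_n)\otimes\Psi_\alpha(\bar z_1,\dots,\bar z_n),
\end{equation}
where $\Phi_\alpha,\Psi_\alpha$ are holomorphic families of genus zero conformal blocks for $V^L,V^R$. We call these theories \emph{rational}.

\begin{prop}
A rational theory satisfies \eqref{gap} and (F2).
\end{prop}

\begin{proof}
The weights lie in finitely many cosets of $\Z$, which gives \eqref{gap}.

For (F2) we use Gui's theorem \cite{Gu}. It concerns a holomorphic family of conformal blocks, for a $C_2$-cofinite vertex operator algebra of CFT type, on possibly disconnected compact Riemann surfaces. Suppose that finitely many pairs of points carry mutually contragredient modules and have disjoint coordinate discs of radii $r_j,r_j'$. Then the series obtained by sewing these pairs with parameters $q_j$ converges absolutely and locally uniformly for $0<|q_j|<r_jr_j'$. Any further marked points needed there may be given the vacuum vector.

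Let $\Phi$ be one of the blocks in \eqref{blocks}, with modules at $z_1,\dots,z_n,\infty$. The complex conjugate of a unitary module is its contragredient. So the complex conjugate of $\Phi$ is a block at $\bar z_1,\dots,\bar z_n,\infty$ for the contragredient modules. Treat the points on this second sphere as independent variables, sew the two spheres along all $n+1$ pairs, and restrict to conjugate configurations.

If $(r_i;\rho)$ is admissible, the discs can be enlarged slightly. So we may take $q_i=r_i^2$ and $q_\infty=\rho^{-2}$. In orthonormal bases, the sewn series is then the squared Hilbert--Schmidt norm of
\[
\rho^{-L_0}\circ\Phi\circ(r_1^{L_0}\otimes\dots\otimes r_n^{L_0}).
\]
This norm is therefore locally bounded in the $z_i$. The same holds for the $\Psi_\alpha$, and hence for \eqref{blocks} with $L_0+\bar L_0$ in place of $L_0$. This implies (F2).
\end{proof}

\subsection{Nontriviality}
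As in \cite{KQ}, a first-order deformation is \emph{trivial} if it is isomorphic to the constant one by a map $1+\epsilon f_1$, with $f_1$ preserving the weights.

\begin{thm}\label{effective}
Let $(F,m_0)$ be a rational unitary $N=(2,2)$ theory, and let $0\ne\phi\in\cM$. In the first-order deformation along $\phi$, some vector of $V^L$ ceases to be killed by $\bar L_{-1}$. This deformation is not trivial.
\end{thm}

\begin{proof}
Put $O=O_\phi(m_0)$, which is nonzero by Lemma \ref{marginal}. Let $M$ be the $V^L$-module generated by $O$. It has integral weights, so we can form the vertex operator algebra $A=V^L\oplus M$ in which $M$ has square zero. For $v\in V^L$, formula \eqref{modes} for $\bar\omega$ and \eqref{skew} give
\[
-\bar L_{-1}'v=[w^{-1}\bar w^0]\,Y(O,w)v=\sum_{n\ge0}\frac{(-1)^{n+1}}{n!}L_{-1}^nv_{(n)}O=O_{(0)}v,
\]
where the last product is taken in $A$.

Suppose that this vanishes for every $v$, so that $O_{(0)}=0$ on $A$. The vector $O$ is primary of weight one, and all $O_{(n)}O$ vanish. By Li's theorem \cite{Li}, the fields
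\[
Y_A\Big(v+\sum_{n\ge1}\frac{(-1)^{n+1}}n\,x^{-n}O_{(n)}v,\ x\Big)
\]
define a new weak $V^L$-module structure on $A$. It is an extension of $V^L$ by $M$, and its operator $\omega_{(0)}$ is $L_{-1}+O_{(-1)}$. All weak $V^L$-modules are semisimple \cite{ABD}, so the extension splits. Thus $L_{-1}+O_{(-1)}$ kills $\one+\mu$ for some $\mu\in M$. This says that $O=-L_{-1}\mu$. Then $\|O\|^2=-\langle L_1O,\mu\rangle=0$, a contradiction.

So $\bar L'_{-1}v\ne0$ for some $v$. A trivialization intertwines the operators $\bar L_{-1}$, by (F4), and would give $\bar L'_{-1}v=-\bar L_{-1}f_1v$. But $f_1v$ has $\bar h=0$, so it is killed by $\bar L_{-1}$ by unitarity.
\end{proof}

\subsection{Landau--Ginzburg and Gepner models}
Let $\cN_k=\cN^0\oplus\cN^1$ be the simple $N=2$ vertex superalgebra of central charge $3k/(k+2)$, where $k\ge1$. Its even part is strongly rational \cite{A,CM}, and its Neveu--Schwarz modules are unitary.

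Let $\mathcal E\subset\Rep(\cN^0)$ consist of the modules having trivial monodromy with $\cN^1$. The sum of $M\otimes M'$ over the simple objects of $\mathcal E$ is a subalgebra of the diagonal algebra of \cite{HK}. It has trivial monodromy with the supercommutative algebra $\cN_k\otimes\cN^0$. So the tensor product of these two algebras, taken in the category, is supercommutative. It is the sum of $M\otimes M'$ over the simple Neveu--Schwarz modules of $\cN_k$, and it is a rational unitary $N=(2,2)$ theory.

Choose the sign of $\bar J$ so that the primaries have $q=\bar q$. Then $\cC^{++}$ has a basis $1,x,\dots,x^k$, where $x^j$ has charge $j/(k+2)$ \cite{LVW}. In a tensor product of such theories, $\cM^{++}$ has a basis of monomials
\[
x_1^{j_1}\cdots x_p^{j_p},\qquad 0\le j_i\le k_i,\qquad \sum_i\frac{j_i}{k_i+2}=1 .
\]
The space $\cM^{--}$ has the same dimension, and $\cM^{+-}=\cM^{-+}=0$. For $p=5$ and $k_i=3$ there are $126-25=101$ such monomials. Theorems \ref{main} and \ref{effective} give the following.

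\begin{cor}
The theory of central charge $9$ attached to $x_1^5+\dots+x_5^5$ lies in a formal family of $N=(2,2)$ theories with $202$ parameters, nontrivial in every direction. The parameters correspond to the $101$ deformations of the polynomial and their conjugates.
\end{cor}

A Gepner model is obtained from such a tensor product by keeping the integrally charged part and extending it by the simple current of spectral flow. It is again rational and unitary, so both theorems apply. By Gepner's computation of the spectra \cite{Ge}, $\dim\cM=2(101+1)=204$ for the quintic model. For the quartic K3 model, with $p=4$ and $k_i=2$, one has $\dim\cM=4\cdot20=80$. These are the real dimensions predicted for the moduli spaces of the sigma models.

\subsection{Simple affine vertex algebras}
We close with the contrasting behavior of a chiral example. Let $\g$ be a simple Lie algebra, and let $L_k(\g)$ be the simple graded quotient of $V^k(\g)$. Kovalchuk and Qi \cite{KQ} showed that $\dim H^2_{1/2}(V^k(\g),V^k(\g))=1$. Linshaw and Qi \cite{LQ} conjectured the statement below. They proved it for positive integer $k$ and for $L_{-4/3}(\mathfrak{sl}_2)$. The admissible levels of $\mathfrak{sl}_2$ are treated in \cite{PR}.

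\begin{thm}
If $L_k(\g)\ne V^k(\g)$, then $H^2_{1/2}(L_k(\g),L_k(\g))=0$.
\end{thm}

\begin{proof}
The case $k=0$ is clear, so let $k\ne0$. Let $\widetilde V$ be a first-order deformation of $L_k(\g)$. By Whitehead's lemma, its weight one Lie algebra is $\g[\epsilon]$. By Nakayama's lemma, $\widetilde V$ is then a quotient of the universal affine vertex algebra over $\C[\epsilon]$ at some level $k+\epsilon k'$.

The kernel is nonzero. It is free over $\C[\epsilon]$ in each weight, because $\widetilde V$ is. Its lowest nonzero piece $I_n$ has weight $n>0$ and is killed by all positive modes. The Sugawara formula shows that the Casimir element of $\g$ acts on $I_n$ by
\[
2n\,(k+h^\vee+\epsilon k').
\]
But $I_n$ is a finite-dimensional $\g$-module, so the Casimir element is diagonalizable over $\C$. Since $\epsilon I_n\ne0$, we get $k'=0$. The singular products of the generators are therefore undeformed, and the deformation is trivial by \cite[Theorem 3.1]{LQ}.
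\end{proof}

\end{document}
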